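\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.75in]{geometry}
\usepackage{enumerate}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{prob*}{Problem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Generic Polynomials and the Number of Their Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jensen, Ledet and Yui conjectured that if a finite group has a generic polynomial, then it has one whose number of parameters is the essential dimension of the group. We disprove this over $\C$ and over cyclotomic fields. For every large prime $\ell$, a group $(\Z/\ell)^4\rtimes \mathrm{SL}_2(\F_3)$ has essential dimension $4$ and generic dimension $5$. One extra parameter always suffices. If the parameters must also take algebraically independent values on the general equation, the excess is unbounded.
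\end{abstract}

Let $G$ be a finite group and $K$ a subfield of $\C$. A monic polynomial $P(t_1,\dots,t_s;x)$ over $K(t_1,\dots,t_s)$ is called \emph{generic} for $G$ if its Galois group is $G$ and every Galois extension with group $G$ of a field containing $K$ is the splitting field of a specialization of $P$. The least possible $s$ is the generic dimension $\gd_K(G)$. Buhler and Reichstein \cite{BR} count parameters in another way: they allow algebraic relations among the coefficients and measure only their transcendence degree. This gives the essential dimension $\ed_K(G)\le\gd_K(G)$. Jensen, Ledet and Yui \cite[\S 8.5]{JLY} conjectured that
\begin{equation}\label{conj}
\gd_K(G)=\ed_K(G)\quad\text{whenever $G$ has a generic polynomial over $K$.}
\end{equation}

The hypothesis is needed, since Saltman \cite{Sa84} found groups with no generic polynomial over $\C$. The equality follows from L\"uroth's theorem when $\ed_K(G)=1$, and from Castelnuovo's theorem when $K=\C$ and $\ed_\C(G)=2$. I know of no earlier counterexample over any field. To produce one, it is not enough to exhibit a resolvent with an irrational field of coefficients. One must control \emph{all} resolvents of the smallest dimension.

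The starting point of this paper is the idea of Tschebotar\"ow \cite{Ts} that the inertia groups along a chain of critical manifolds are inherited by every resolvent. He used it to bound the number of parameters from below. Here we study the case in which such a bound is attained. We choose a group with so large an inertia group that the space of roots of any smallest resolvent must be a torus. The rest of the group determines the lattice of that torus, and with it the field of coefficients. A second examination of inertia groups shows that this field is not rational.

For each $k\ge1$ and each sufficiently large prime $\ell$ we obtain a group
$$G_k=(\Z/\ell)^{4k}\rtimes(\mathrm{SL}_2(\F_3)\wr S_k)$$
with the following invariants over every $K\subset\C$ that contains the $4\ell$-th roots of unity. The last column counts parameters that remain independent on the general equation. It is defined in Section 1, and it is finite for these groups.

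\begin{center}
\begin{tabular}{c | c c c}
 & $\ed$ & $\gd$ & $\fd$\\
\hline
$G_1$ & $4$ & $5$ & $\ge5$\\
$G_k$, $k\ge5$ & $4k$ & $4k+1$ & $\ge 4k+\lfloor k/2\rfloor$
\end{tabular}
\end{center}

We also show that $\gd_K(G)\le\ed_K(G)+1$ for every group that has a generic polynomial. Thus (\ref{conj}) fails by exactly as much as it can.

Several of the tools come from earlier work. The study of finite groups of birational transformations through the boundedness of Fano varieties is due to Prokhorov and Shramov \cite{PS}, and Reichstein \cite{Re} applied their results to essential dimension. That large abelian groups of maximal rank force rationality and toric structure was shown by Xu \cite{Xu} and Moraga \cite{Mo}. We need a version that keeps track of the normalizer, and prove it in Section 4. The Brauer obstruction for multiplicative invariants is Saltman's \cite{Sa90}. A lattice of rank four for $\mathrm{SL}_2(\F_3)$ on which it is nonzero occurs in the tables of Hoshi, Kang and Yamasaki \cite{HKY}; we give a direct proof of the case we use.

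\begin{center}\section{Critical manifolds of a monomial group}\end{center}

Let $V$ be a finite-dimensional representation of $G$ over $K$. By a \emph{resolvent} of $G$ over $K$ we mean a $G$-stable field $K\subset L\subset K(V)$, for some $V$, on which $G$ acts faithfully. Its \emph{dimension} is its transcendence degree, and $L^G$ is its \emph{field of coefficients}. The least dimension of a resolvent is $\ed_K(G)$; by \cite{BR} every faithful $V$ gives the same minimum. Extending scalars shows that $\ed_\C(G)\le\ed_K(G)$. We call a resolvent \emph{free} if $L^G$ is purely transcendental over $K$, and write $\fd_K(G)$ for the least dimension of a free resolvent.

We first record Tschebotar\"ow's principle in a form valid for rational transformations, which is due to Buhler and Reichstein \cite{BR}.

\begin{lemma}\label{chain}
Let an elementary abelian $p$-group $E$ act linearly on a complex vector space $V$. Let $\C\subset F\subset\C(V)$ be an $E$-stable field of transcendence degree $s$. Then a subgroup of index at most $p^s$ in $E$ acts trivially on $F$.
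\end{lemma}

\begin{proof}
Choose coordinates $x_1,\dots,x_N$ in which $E$ is diagonal. The chain
$$\{x_1=0\}\supset\{x_1=x_2=0\}\supset\dots\supset\{0\}$$
defines a valuation $\nu:\C(V)^*\to\Z^N$, the exponent of the lexicographically lowest term. Let $\chi_a$ be the character by which $E$ acts on the monomial $x^a$. Functions with linearly independent values are algebraically independent, so $\nu(F^*)$ has rank at most $s$. Hence the common kernel of the $\chi_a$ with $a\in\nu(F^*)$ has index at most $p^s$. If $g\in E$ acts nontrivially on $F$, there is $f\in F^*$ with $gf=\zeta f$ and $\zeta\neq1$. Then $\chi_{\nu(f)}(g)=\zeta$, so $g$ is not in this kernel.
\end{proof}

Let $\mathbb H$ be the algebra of Hamilton quaternions over $\Q$, and let $\mathcal O$ be the Hurwitz order, spanned by $1,i,j$ and $\omega=(-1+i+j+ij)/2$. Its group of units is
$$W=Q\rtimes\langle\omega\rangle\cong\mathrm{SL}_2(\F_3),\qquad Q=\{\pm1,\pm i,\pm j,\pm ij\}=[W,W].$$
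Let $\Lambda$ be the lattice $\mathcal O$ with $W$ acting by left multiplication. For $w\ne1$ the element $1-w$ is invertible in $\mathbb H$. Therefore
\begin{equation}\label{coinv}
\text{the group of coinvariants $\Lambda_D$ is finite for every subgroup $1\ne D\subset W$.}
\end{equation}

For $k\ge1$ put $W_k=W^k\rtimes S_k$, $\Lambda_k=\Lambda^k$ and $M_k=\Lambda_k\otimes\Q$. The representation $M_k$ of $W_k$ is irreducible over $\Q$, since it is the sum of $k$ non-isomorphic irreducible $W^k$-modules that are permuted transitively.

\begin{lemma}\label{lattice}
Every $W_k$-stable lattice of full rank in $M_k$ is isomorphic to $\Lambda_k$. In particular $\Lambda_k$ is isomorphic to its dual.
\end{lemma}

\begin{proof}
If $w$ lies in one factor of $W^k$, then $1-w$ acts as zero on all the other summands of $M_k=\mathbb H^k$. Since $1-(-1)=2$ and $(1-\omega)(1-\omega^2)=3$, the image of $\Z[W^k]$ contains the projections onto the summands. A stable lattice therefore has the form $J^k$, where $J\subset\mathbb H$ is a fractional left ideal of $\mathcal O$. The order $\mathcal O$ is Euclidean, so $J=\mathcal Oq$, and right multiplication by $q$ is the required isomorphism. The last assertion follows because rational representations of finite groups are self-dual.
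\end{proof}

Let $\ell>\max(3,k)$ be a prime, so that $\ell$ does not divide $|W_k|$. Define
\begin{equation}\label{group}
A=\Hom(\Lambda_k,\mu_\ell)\cong(\Z/\ell)^{4k},\qquad G_k=A\rtimes W_k.
\end{equation}
Suppose that $\mu_{4\ell}\subset K$, and let $K(\Lambda_k)$ be the field of fractions of the group algebra of $\Lambda_k$. The group $G_k$ acts faithfully on it: $W_k$ permutes the monomials, and $A$ multiplies them by roots of unity.

By Lemma \ref{lattice} we can embed $\Lambda_k$ as a saturated sublattice of $\Z[W_k]$. Then $K(\Lambda_k)$ is contained in the field $K(V)=K(x_w:w\in W_k)$, on which
$$\widetilde G=\Hom(\Z[W_k],\mu_\ell)\rtimes W_k$$
acts linearly. The restriction map $\Hom(\Z[W_k],\mu_\ell)\to A$ is surjective, and by Maschke's theorem it has a $W_k$-equivariant section. If $A'$ is its kernel, then $\widetilde G=A'\rtimes G_k$. So $V$ is a representation of $G_k$, and $K(\Lambda_k)$ is a resolvent of dimension $4k$. Lemma \ref{chain}, applied to $A$, shows that there is none of smaller dimension.

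The field $K(V)^{A'}$ is another resolvent. Its field of coefficients is $K(x_w^\ell:w\in W_k)^{W_k}$, and we claim that it is stably rational. By the no-name lemma we may check this on any faithful representation of $W_k$. Since $\sqrt{-1}\in K$, we have $W\subset\mathrm{GL}_2(K)$, and we take the representation $(K^2)^k$. The field $K(x,y)^W$ is rational: $K(x/y)^W$ is rational by L\"uroth's theorem, and one adjoins a homogeneous invariant of least positive degree. It remains to divide by $S_k$ permuting $k$ pairs of variables, which gives a stably rational field by the no-name lemma again. Adjoining invariant variables to $V$ now gives a free resolvent. We have proved:

\begin{theorem}\label{ed}
If $\mu_{4\ell}\subset K$, then $\ed_K(G_k)=4k$ and $\fd_K(G_k)<\infty$.
\end{theorem}

\begin{center}\section{Inertia groups and the Brauer group}\end{center}

We now study the field of coefficients
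$$\Omega_k=\C(\Lambda_k)^{W_k}$$
of the resolvent of dimension $4k$ just constructed.

\begin{lemma}\label{coh}
We have $H^1(W,\Lambda)=0$. The group $H^2(W,\Lambda)$ is nonzero and is killed by $2$.
\end{lemma}

\begin{proof}
Both groups are killed by $2$, since the central element $-1$ acts as $-1$. Put $\pi=1+i$. The ideal $\mathcal O\pi=\pi\mathcal O$ has quotient $\F_4$, on which $Q$ acts trivially and $\omega$ acts as a primitive cube root of unity. Right multiplication by $\pi$ gives an exact sequence of $W$-modules
$$0\to\Lambda\to\Lambda\to\F_4\to0.$$
As $\F_4^W=0$, the map $\pi$ is injective on $H^1(W,\Lambda)$. Its square is zero there, because $\pi^2=2i$. Hence $H^1(W,\Lambda)=0$, and $H^1(W,\F_4)$ injects into $H^2(W,\Lambda)$. Finally,
$$H^1(W,\F_4)=\Hom_{\langle\omega\rangle}(Q/\{\pm1\},\F_4)\ne0,$$
since both modules are the two-dimensional irreducible $\F_2\langle\omega\rangle$-module.
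\end{proof}

A Brauer class of a finitely generated extension of $\C$ is \emph{unramified} if its residue vanishes at every discrete valuation of rank one that is trivial on $\C$. Restriction and corestriction preserve unramified classes, and a purely transcendental extension of $\C$ has none except zero; see \cite{CS}.

Fix a nonzero element of $H^2(W,\Lambda)$, and let $\alpha$ be its image in $H^2(W,\C(\Lambda)^*)\subset\Br(\Omega_1)$.

\begin{lemma}\label{unr}
The class $\alpha$ has order $2$ and is unramified.
\end{lemma}

\begin{proof}
The quotient of $\C(\Lambda)^*$ by $\C^*\times\Lambda$ is the group of divisors on the torus. This is a permutation module, so its $H^1$ vanishes. Hence $\alpha\ne0$, and $2\alpha=0$ by Lemma \ref{coh}.

Let $v$ be a valuation of $\Omega_1$ as above, and extend it to $\C(\Lambda)$. Let $R$ be the completed valuation ring of the extension, $\mathfrak m$ its maximal ideal, $D\subset W$ the decomposition group and $I\subset D$ the inertia group. Over the completion of $\Omega_1$, the class $\alpha$ is given by a cocycle of $D$ with values in $\Lambda$. If $D=1$, it is zero there. If $D\ne1$, the valuation is a $D$-invariant homomorphism $\Lambda\to\Z$, so (\ref{coinv}) gives $\Lambda\subset R^*$.

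If $I=1$, the extension is unramified and the cocycle has values in units. Its crossed product is an Azumaya algebra over $R^D$, so the residue vanishes.

If $I\ne1$, the map $\Lambda\to(R/\mathfrak m)^*$ factors through the finite group $\Lambda_I$. Its values are roots of unity, so $\Lambda\subset\C^*\times(1+\mathfrak m)$. The group $1+\mathfrak m$ is uniquely divisible. Also $H^2(D,\C^*)=0$, since the Sylow subgroups of $D$ are cyclic or quaternion. Thus $\alpha$ vanishes over the completion.
\end{proof}

Let $H=W\times W_{k-1}\subset W_k$ be the stabilizer of the first summand of $\Lambda_k$, with $W_0=1$. That summand gives an inclusion $\Omega_1\subset\C(\Lambda_k)^H$. Let $\alpha_k\in\Br(\Omega_k)$ be the corestriction of $\alpha$ from $\C(\Lambda_k)^H$. We bound its index by the integrality of characteristic classes, a method used for unramified classes by Kresch \cite{Kr}.

\begin{theorem}\label{index}
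The class $\alpha_k$ is unramified, and its index is divisible by $2^k$.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{unr}. Let $S$ be a projective model of $\Omega_1$. The restriction of $\alpha_k$ to $\C(\Lambda_k)^{W^k}=\C(S^k)$ is the sum of the pullbacks of $\alpha$ from the $k$ factors. It suffices to show that the index $r$ of this sum is divisible by $2^k$.

Let $Y\to S$ be a morphism from a smooth projective variety whose generic fibre is a Severi--Brauer variety of $\alpha$. Since $S$ is unirational, $Y$ is rationally connected \cite{GHS}. So every class in $H^2(Y,\Z)$ is the class of a line bundle. If a line bundle has degree $e$ on a general fibre, then $e\alpha=0$, and $e$ is even. Let $\lambda\in H_2(Y,\Z)$ be the class of a line in a general fibre. All integral cohomology classes are even on $\lambda$, so $\lambda=2\gamma$ modulo torsion for some $\gamma\in H_2(Y,\Z)$. Represent $\gamma$ by a map $\Sigma\to Y$ from a closed oriented surface.

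The generic fibre of $Y^k\to S^k$ carries a vector bundle that becomes $\mathcal O(1,\dots,1)^{\oplus r}$ over the algebraic closure. Indeed, the tensor product of the duals of the $k$ tautological bundles is a module over a central simple algebra of index $r$, whose degree equals the rank of that bundle; take the image of a primitive idempotent. Extend this bundle to a coherent sheaf $\mathcal E$ on $Y^k$. Then
$$r=\langle\ch(\mathcal E),\lambda\times\dots\times\lambda\rangle=2^k\langle\ch(\mathcal E),\gamma\times\dots\times\gamma\rangle.$$
The last pairing is computed on $\Sigma^k$. It is an integer, because the Chern character of any complex $K$-theory class on a product of closed oriented surfaces is integral.
\end{proof}

Property (\ref{coinv}) has one more consequence, which will supply an origin for the torus found in Section 4.

\begin{lemma}\label{split}
Let $W$ act linearly on $V$, and let $\C\subset F\subset\C(V)^W$ be a field. Let $\widetilde\Lambda\subset\C(V)^*$ be a $W$-stable subgroup containing $F^*$, with $\widetilde\Lambda/F^*\cong\Lambda$. Then $\widetilde\Lambda\to\Lambda$ has a $W$-equivariant section.
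\end{lemma}

\begin{proof}
The group $B=F^*/\C^*$ lies in $\C(V)^*/\C^*=\Div(V)$, so it is free abelian, and $W$ acts trivially on it. By Lemmas \ref{lattice} and \ref{coh}, $H^1(W,\Hom(\Lambda,B))=0$. We therefore have an equivariant section
$$\sigma:\Lambda\to\widetilde\Lambda/\C^*\subset\Div(V).$$
The multiplicity of $\sigma(\cdot)$ along a prime divisor is a homomorphism $\Lambda\to\Z$, invariant under the stabilizer of that divisor. By (\ref{coinv}) it vanishes unless the stabilizer is trivial. The prime divisors with trivial stabilizer span a free $\Z[W]$-module, which can be lifted equivariantly to $\C(V)^*$. Composing $\sigma$ with this lift gives the required section.
\end{proof}

\begin{center}\section{Three ways of counting parameters}\end{center}

The numbers $\ed$, $\gd$ and $\fd$ answer three forms of one question.

\begin{prob*}[Essential dimension]
Find a resolvent whose field of coefficients has the least transcendence degree.
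\end{prob*}

\begin{prob*}[Generic dimension]
Find an equation with group $G$, in the fewest independent parameters, that specializes to every extension with group $G$. The values given to the parameters may satisfy relations.
\end{prob*}

\begin{prob*}[Free resolvents]
Find a resolvent whose field of coefficients is generated by the fewest algebraically independent elements.
\end{prob*}

To compare them we use a standard specialization argument; see \cite{Sa82} and \cite{KM}.

\begin{lemma}\label{special}
Let $L\subset K(V)$ be a resolvent, with $L^G=K(y_1,\dots,y_s)$ and $L=L^G(\theta)$. Let $P(t;x)$ be a monic polynomial over $K(t_1,\dots,t_s)$ whose coefficients are defined at $t=y$, and suppose that $P(y;x)=\prod_{g\in G}(x-g\theta)$. Then every Galois extension $N'/N$ with group $G$ and $N\supset K$ is the splitting field of a specialization of $P$.
\end{lemma}

\begin{proof}
By Hilbert's Theorem 90, $(V\otimes_KN')^G$ is an $N$-form of $V\otimes_KN'$, so it is Zariski dense. Choose a point $z$ in it such that the $y_i$ and the $g\theta$ are defined at $z$, the coefficients of $P$ are defined at $y(z)$, and the values $(g\theta)(z)$ are distinct. Evaluation at $z$ is $G$-equivariant. Hence $y(z)\in N^s$, and the roots of $P(y(z);x)$ form a free orbit of $G$ in $N'$. They generate $N'$ over $N$.
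\end{proof}

For a free resolvent we may take the $y_i$ to be independent and $P$ to be the minimal polynomial of $\theta$. Thus
\begin{equation}\label{gdfd}
\gd_K(G)\le\fd_K(G).
\end{equation}

\begin{lemma}\label{converse}
If $G$ has a generic polynomial over $K$ with $s\le\ed_\C(G)$ parameters, then $G$ has a free resolvent over $\C$ of dimension $\ed_\C(G)$.
\end{lemma}

\begin{proof}
Let $P$ be the polynomial and $V$ a faithful complex representation. Then $\C(V)$ is the splitting field over $\C(V)^G$ of some $P(a;x)$ with $a\in(\C(V)^G)^s$. The $a_i$ and the roots generate over $\C$ a resolvent $L$ of dimension at most $s$. So $s=\ed_\C(G)$, and the $a_i$ are algebraically independent over $\C$. The Galois group of $P(a;x)$ over $\C(a)$ is then a subgroup of that of $P$ over $K(t)$. This gives $[L:\C(a)]\le|G|=[L:L^G]$, whence $L^G=\C(a)$.
\end{proof}

Suppose now that $G$ has a generic polynomial over $K$. By \cite{Le}, it has a generic extension in the sense of Saltman \cite{Sa82}. This is a Galois $G$-algebra over a ring $K[u_1,\dots,u_r,1/f]$ from which every Galois $G$-algebra over a field containing $K$ is obtained by specialization.

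Let $L$ be a resolvent of dimension $n=\ed_K(G)$, and write $L^G=K(y_1,\dots,y_{n+1})$. Let $R$ be the localization of $K[t_1,\dots,t_{n+1}]$ at the kernel of $t\mapsto y$. It is a discrete valuation ring with residue field $L^G$. The extension $L/L^G$ is obtained by giving the $u_i$ values in $L^G$. Lift these values to $R$. Then $f$ takes a unit value, and we obtain a Galois $G$-algebra $R'$ over $R$ whose reduction is $L$.

Since $L$ is a field, $R'$ is a discrete valuation ring. Its field of fractions is a Galois extension of $K(t)$ with group $G$. Lift a primitive element of $L/L^G$ to $\theta'\in R'$. The polynomial $\prod_g(x-g\theta')$ has distinct roots, so its group over $K(t)$ is $G$. By Lemma \ref{special} it is generic. This gives:

\begin{theorem}\label{plusone}
If $G$ has a generic polynomial over $K$, then $\gd_K(G)\le\ed_K(G)+1$.
\end{theorem}

\begin{center}\section{The form of a resolvent with few parameters}\end{center}

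We use the following results of birational geometry. Varieties over a non-closed field are called terminal, Fano or rationally connected if they become so over the algebraic closure.

\begin{enumerate}[a)]
\item Let a finite group $G$ act on a unirational field $L\ne\C$ over $\C$. Then there is a $G$-stable subfield $F\supset\C$ of smaller transcendence degree such that $L$ is the function field of a terminal Fano variety over $F$, on which $G$ acts biregularly and compatibly with its action on $F$. This is the generic fibre of an equivariant Mori fibre space; see \cite{BCHM} and \cite{Pr}.

\item Terminal Fano varieties $\Phi$ of dimension at most $d$ in characteristic zero form a bounded family \cite{Bi}. So there are numbers $m,h,e$, depending only on $d$, such that $-mK_\Phi$ is a very ample Cartier divisor, $\dim H^0(\Phi,-mK_\Phi)\le h$, and the ideal of the corresponding embedding is generated in degrees at most $e$.

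\item Terminal Fano varieties are rationally connected \cite{Zh}. A fibration with rationally connected base and generic fibre has rationally connected total space \cite{GHS}.
\end{enumerate}

\begin{lemma}\label{torus}
Given $d$ and $k$, the following holds for all sufficiently large $\ell$. Let $G_k$ act as in {\rm a)} on a terminal Fano variety $\Phi$ of dimension at most $d$ over $F$. Suppose that $A$ acts trivially on $F$ and nontrivially on $\Phi$. Then there is a complex torus $T$, acting faithfully on $\Phi$ over $F$, such that $T$ is normalized by $G_k$ and contains the image of $A$. Moreover, the character lattice of $T$ spans a nonzero direct sum of copies of $M_k$, and $F(\Phi)$ is generated over $F$ by semi-invariants of $T$.
\end{lemma}

\begin{proof}
The group $G_k$ acts semilinearly on $U=H^0(\Phi,-mK_\Phi)$, and $A$ acts linearly. Write $U=\bigoplus_{\chi\in\Xi}U_\chi$, where $\Xi$ is the set of characters of $A$ that occur. The torus $\mathbb G_m^\Xi$ acts on $U$ by a scalar on each $U_\chi$, and $A$ acts through this torus. The group $G_k$ normalizes it by permuting $\Xi$, and this permutation action factors through $W_k$.

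Let $Z\subset\mathbb G_m^\Xi$ be the stabilizer of the homogeneous ideal $\bigoplus I_j$ of $\Phi$. An element lies in $Z$ exactly when it preserves the lines
$$\textstyle\bigwedge^{\dim I_j}I_j\subset\bigwedge^{\dim I_j}\operatorname{Sym}^jU\qquad(j\le e).$$
This means that, for each $j$, all the characters occurring in a generator of the line take the same value on the element. The number $|\Xi|$ and the exponents of these characters are bounded in terms of $h$ and $e$. So $Z$ is one of finitely many diagonalizable groups, taken from a list that depends only on $d$. For large $\ell$ the number of components of $Z$ is prime to $\ell$, and $A$ maps into the identity component $Z^0$.

Let $T_0$ be the quotient of $Z^0$ that acts faithfully on $\Phi$. It is normalized by $G_k$, and the map $A\to T_0[\ell]$ is nonzero and $W_k$-equivariant. Let $\epsilon\in\Z[1/|W_k|][W_k]$ be the central idempotent belonging to $M_k$. Let $T\subset T_0$ be the subtorus whose rational cocharacter space is the image of $\epsilon$. Since $\ell\nmid|W_k|$, we have $T[\ell]=\epsilon\, T_0[\ell]$. By (\ref{group}) and the self-duality of $M_k$, the idempotent $\epsilon$ acts as the identity on $A$. Hence $T$ contains the image of $A$, and in particular $T\ne1$. Finally, $F(\Phi)$ is generated by ratios of vectors from the spaces $U_\chi$, which are semi-invariants.
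\end{proof}

Fix $k$, and take $\ell$ large enough for Lemma \ref{torus} with $d=5k$.

\begin{theorem}\label{form}
Let $L\subset\C(V)$ be a resolvent of $G_k$ of dimension $4k+c$. Suppose that $c=0$, or that $k\ge5$ and $c<\lfloor k/2\rfloor$. Then $L^{G_k}$ is the function field of a rationally connected variety of dimension $c$ over $\Omega_k$. In particular, every resolvent of dimension $4k$ has field of coefficients isomorphic to $\Omega_k$.
\end{theorem}

\begin{proof}
\emph{1) The torus.} Repeated use of a) gives a chain of $G_k$-stable fields
$$L=L_0\supset L_1\supset\dots\supset L_q=\C,$$
each the function field of a terminal Fano variety over the next. Let $L_i$ be the last one on which $A$ acts nontrivially, and apply Lemma \ref{torus} to $L_i/L_{i+1}$. The dimension of $T$ is a positive multiple of $4k$ and is at most $4k+c<8k$. So it equals $4k$.

Put $F'=L_i^T$. The action of $T$ is faithful, so every character of $T$ is the weight of a semi-invariant in $L_i$. Semi-invariants whose weights form a basis are algebraically independent over $F'$ and generate $L_i$ over $F'$. In particular $F'$ has transcendence degree at most $c$.

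The characters of $T$ that are trivial on the image of $A$ form a lattice of full rank in $M_k$. By Lemma \ref{lattice} it is isomorphic to $\Lambda_k$. The nonzero semi-invariants with these weights generate $L_i^A$. They form a group $\widetilde\Lambda_k$, which lies in an exact sequence of $W_k$-modules
\begin{equation}\label{ext}
1\to F'^*\to\widetilde\Lambda_k\to\Lambda_k\to0.
\end{equation}

\emph{2) The action on $F'$.} Regard $Q$ as a subgroup of the first factor of $H=W\times W_{k-1}$. We claim that there is a subgroup $Q\subset W'\subset H$ that acts trivially on $F'$ and projects isomorphically onto the first factor $W$.

If $c=0$, then $F'=\C$, and we take $W'=W$. Otherwise apply Lemma \ref{chain} to the subgroup of $S_k$ generated by $\lfloor k/2\rfloor$ disjoint transpositions. Since $c<\lfloor k/2\rfloor$, some nontrivial permutation acts trivially on $F'$. As $k\ge5$, the kernel of the action of $W_k$ on $F'$ contains the alternating group. Being normal, it contains all elements $(w,w^{-1},1,\dots,1)$ and $(w',1,w'^{-1},1,\dots,1)$. Their commutators generate $Q$. We take for $W'$ the group generated by $Q$ and $(\omega,\omega^{-1},1,\dots,1)$.

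\emph{3) The sequence {\rm(\ref{ext})} splits.} The module $\Lambda_k$ is induced from the $H$-module $\Lambda$. So it suffices to split (\ref{ext}) over the first summand, equivariantly for $H$. The obstruction is a class
$$\xi\in H^1(H,\Hom(\Lambda,F'^*)).$$
By Lemma \ref{split}, its restriction to $W'$ vanishes, and hence so does its restriction to $Q$. Therefore $\xi$ comes from $H^1(H/Q,\Hom(\Lambda_Q,F'^*))$. Now $\Lambda_Q=\mathcal O/\pi\mathcal O=\F_4$, so the coefficient module is $\Hom(\F_4,\{\pm1\})$. The element $\omega$ of the first factor is central in $H/Q$ and has no nonzero fixed vector in this module. The cohomology group is therefore zero, and $\xi=0$.

Thus $L_i^A=F'(\Lambda_k)$ contains $\C(\Lambda_k)$ with its standard action of $W_k$, and $L^{G_k}$ contains $\Omega_k$.

\emph{4) The fibre.} Call an extension rationally connected if it is the function field of a rationally connected variety. By c), $L/L_i$ is such an extension. If $A_1$ is the kernel of the action of $A$ on $L_i$, then so is $L^{A_1}/L_i$. The latter is the base change of $L^A/L_i^A$ to $L_i$, so $L^A/L_i^A$ is rationally connected. The extension $L_i^A/\C(\Lambda_k)$ is a base change of the unirational field $F'/\C$. By c) again, $L^A/\C(\Lambda_k)$ is rationally connected. Since $W_k$ acts faithfully on $\C(\Lambda_k)$, this extension is the base change of $L^{G_k}/\Omega_k$, which proves the theorem.
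\end{proof}

We can now show that none of the resolvents in Theorem \ref{form} is free. Suppose that $L^{G_k}$ is purely transcendental over $\C$. The class $\alpha_k$ is unramified, so it vanishes in $\Br(L^{G_k})$. Let $X$ be a smooth projective model of $L^{G_k}$ over $\Omega_k$. The group $\Br(X)$ injects into the Brauer group of the function field. Hence $\alpha_k$ is split by the residue field of every closed point of $X$, and its index divides the degree of every zero-cycle on $X$.

On the other hand, $X$ is rationally connected of dimension $c$, so its structure sheaf has Euler characteristic $1$. The Todd polynomial of degree $c$ becomes integral after multiplication by
$$\delta=\prod_p p^{\lfloor c/(p-1)\rfloor}$$
\cite[Lemma 1.7.3]{Hi}. By the Riemann--Roch theorem, an integral polynomial in the Chern classes of $X$ is a zero-cycle of degree $\delta$; the same device is used in \cite{KZ}. The power of $2$ in $\delta$ is $2^c$, so Theorem \ref{index} gives $k\le c$. This contradicts the hypothesis on $c$.

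Now let $\mu_{4\ell}\subset K\subset\C$. By Theorem \ref{ed} and (\ref{gdfd}), $G_k$ has a generic polynomial over $K$. The case $c=0$ and Lemma \ref{converse} show that it has none with $4k$ or fewer parameters, while Theorem \ref{plusone} gives one with $4k+1$. A free resolvent over $K$ gives one over $\C$ by extension of scalars. We arrive at the main result:

\begin{theorem}\label{main}
Let $k\ge1$, let $\ell$ be a prime that is sufficiently large in terms of $k$, and let $\Q(\mu_{4\ell})\subset K\subset\C$. Then the group $G_k$ of {\rm(\ref{group})} has a generic polynomial over $K$, and
$$\ed_K(G_k)=4k,\qquad\gd_K(G_k)=4k+1.$$
In particular, conjecture {\rm(\ref{conj})} is false. If $k\ge5$, then moreover
$$4k+\lfloor k/2\rfloor\le\fd_K(G_k)<\infty.$$
\end{theorem}

Two questions are left open by this method.

\begin{enumerate}[1)]
\item \textbf{The rational ground field.} The prime $\ell$ comes from b), and I have not made it explicit. The construction also needs the $\ell$-th roots of unity in $K$. It does not decide whether (\ref{conj}) fails for $K=\Q$.

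\item \textbf{Three parameters.} Over $\C$ the equality (\ref{conj}) holds when the essential dimension is at most $2$, and it can fail when the essential dimension is $4$. The case of essential dimension $3$ remains.
\end{enumerate}

\begin{thebibliography}{BCHM10}

\bibitem[Bir21]{Bi} C.~Birkar. Singularities of linear systems and boundedness of Fano varieties. {\em Ann. of Math.}, 193:347--405, 2021.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan. Existence of minimal models for varieties of log general type. {\em J. Amer. Math. Soc.}, 23:405--468, 2010.

\bibitem[BR97]{BR} J.~Buhler and Z.~Reichstein. On the essential dimension of a finite group. {\em Compositio Math.}, 106:159--179, 1997.

\bibitem[CS21]{CS} J.-L.~Colliot-Th\'el\`ene and A.~Skorobogatov. {\em The Brauer--Grothendieck Group}. Springer, 2021.

\bibitem[GHS03]{GHS} T.~Graber, J.~Harris and J.~Starr. Families of rationally connected varieties. {\em J. Amer. Math. Soc.}, 16:57--67, 2003.

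\bibitem[Hir66]{Hi} F.~Hirzebruch. {\em Topological Methods in Algebraic Geometry}. Springer, 1966.

\bibitem[HKY23]{HKY} A.~Hoshi, M.~Kang and A.~Yamasaki. Multiplicative invariant fields of dimension $\le6$. {\em Mem. Amer. Math. Soc.}, 283, 2023.

\bibitem[JLY02]{JLY} C.~U.~Jensen, A.~Ledet and N.~Yui. {\em Generic Polynomials: Constructive Aspects of the Inverse Galois Problem}. Cambridge University Press, 2002.

\bibitem[KM00]{KM} G.~Kemper and E.~Mattig. Generic polynomials with few parameters. {\em J. Symbolic Comput.}, 30:843--857, 2000.

\bibitem[KZ24]{KZ} J.~Koll\'ar and Z.~Zhuang. Essential dimension of isogenies. arXiv:2402.15362.

\bibitem[Kre03]{Kr} A.~Kresch. Hodge-theoretic obstruction to the existence of quaternion algebras. {\em Bull. London Math. Soc.}, 35:109--116, 2003.

\bibitem[Led00]{Le} A.~Ledet. Generic extensions and generic polynomials. {\em J. Symbolic Comput.}, 30:867--872, 2000.

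\bibitem[Mor20]{Mo} J.~Moraga. Kawamata log terminal singularities of full rank. Preprint, 2020.

\bibitem[Pro21]{Pr} Yu.~Prokhorov. Equivariant minimal model program. {\em Russian Math. Surveys}, 76:461--542, 2021.

\bibitem[PS16]{PS} Yu.~Prokhorov and C.~Shramov. Jordan property for Cremona groups. {\em Amer. J. Math.}, 138:403--418, 2016.

\bibitem[Rei18]{Re} Z.~Reichstein. The Jordan property of Cremona groups and essential dimension. {\em Arch. Math.}, 111:449--455, 2018.

\bibitem[Sal82]{Sa82} D.~Saltman. Generic Galois extensions and problems in field theory. {\em Adv. Math.}, 43:250--283, 1982.

\bibitem[Sal84]{Sa84} D.~Saltman. Noether's problem over an algebraically closed field. {\em Invent. Math.}, 77:71--84, 1984.

\bibitem[Sal90]{Sa90} D.~Saltman. Multiplicative field invariants and the Brauer group. {\em J. Algebra}, 133:533--544, 1990.

\bibitem[Tsc43]{Ts} N.~G.~Tschebotar\"ow. The problem of resolvents and critical manifolds. {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 7:123--146, 1943. English translation by H.~Knight, 2020.

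\bibitem[Xu18]{Xu} J.~Xu. Finite $p$-groups of birational automorphisms and characterizations of rational varieties. arXiv:1809.09506.

\bibitem[Zha06]{Zh} Q.~Zhang. Rational connectedness of log $\Q$-Fano varieties. {\em J. Reine Angew. Math.}, 590:131--142, 2006.

\end{thebibliography}

\end{document}
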